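# Rotation-invariant stability conditions in higher Auslander–Reiten theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a Bridgeland stability condition on a $\mathbb C$-linear stable $\infty$-category induces one on every term of each of its higher Waldhausen $\mathsf S_\bullet$-constructions, in such a way that the paracyclic rotation rotates the phases. The central charge is the complex volume of simplices in a cyclic polytope. In particular, every higher Auslander algebra of type $\mathbb A$, and hence the Fukaya category of every symmetric power of a marked disk, carries a Serre-invariant stability condition. All indecomposable objects of the cluster tilting subcategory are stable for it. The same holds for the higher analogues of the Dynkin quivers which arise from module categories over quantum $\mathfrak{sl}_{m+1}$.

## Introduction

The higher Auslander algebras $A_\ell^{(m)}$ of type $\mathbb A$ [Iya11] are the $m$-dimensional counterparts of the quiver $1\to\cdots\to\ell$. Throughout, we fix $n>m\ge1$ and put
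$$h=n+1,\qquad \ell=h-m,\qquad \zeta=e^{2\pi i/h}.$$

Dyckerhoff, Jasso and Walde [DJW19] identified $\operatorname{perf}A_\ell^{(m)}$ with the $n$-th term $\mathsf S_n^{\langle m\rangle}(\operatorname{perf}\mathbb C)$ of the $m$-dimensional Waldhausen construction, and showed that this construction is paracyclic. The indecomposable objects $M_x$ of the $m$-cluster tilting subcategory are indexed by the *non-degenerate paracyclic simplices*, that is, by the strictly increasing sequences of integers $x=(x_a)_{a\in\mathbb Z}$ with $x_{a+m+1}=x_a+h$. The paracyclic rotation $\rho$ sends $M_x$ to $M_{x+1}$ and is the inverse of the higher Auslander–Reiten translation.

For $m=1$ this combinatorics comes from Euclidean geometry. The object $M_x$ is a chord of the regular $h$-gon. The vector $\zeta^{x_1}-\zeta^{x_0}$ is its central charge for a stability condition in which all chords are stable and $\rho$ rotates the phases [Tak05, KST07]. We prove that this geometry exists in all dimensions and with arbitrary linear coefficients.

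**Theorem A.** *Let $\mathcal C$ be a $\mathbb C$-linear stable $\infty$-category with a stability condition $(Z,\mathcal P)$. Then $\mathsf S_n^{\langle m\rangle}(\mathcal C)\simeq\mathcal C\otimes\operatorname{perf}A_\ell^{(m)}$ has a stability condition $(Z_G,\mathcal P_G)$ with the following properties.*

1. *The central charge is*
$$Z_G(X\boxtimes M_x)=Z(X)\prod_{0\le a<b\le m}\frac{\zeta^{x_b}-\zeta^{x_a}}{\zeta^b-\zeta^a}.$$
2. *For all $\phi$ we have $\rho\,\mathcal P_G(\phi)=\mathcal P_G\big(\phi+\frac{m(m+1)}{n+1}\big)$.*
3. *If $X$ is stable (resp. semistable), then so is every $X\boxtimes M_x$.*

The *global dimension* of a stability condition is the supremum of the numbers $\phi'-\phi$ with $\operatorname{Hom}(\mathcal P(\phi),\mathcal P(\phi'))\neq0$, see [Qiu18].

**Corollary B.** *The category $\operatorname{perf}A_\ell^{(m)}$ has a stability condition for which all $M_x$ are stable and the Serre functor raises all phases by $\frac{m(n-m)}{n+1}$. This number is its global dimension, and no stability condition has smaller global dimension.*

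By [DJW19], a central charge on $\operatorname{perf}A_\ell^{(m)}$ is an $m$-cocycle on $\Delta^n$. Up to a constant, ours integrates $dw_1\wedge\dots\wedge dw_m$ over the $m$-simplices of the $2m$-dimensional cyclic polytope with vertices $(\zeta^k,\dots,\zeta^{mk})\in\mathbb C^m$. By [DJL21], the same category is the partially wrapped Fukaya category of the $m$-th symmetric power of a disk with $h$ stops. There $Z_G$ becomes the period of the holomorphic volume form of $\operatorname{Sym}^m\mathbb C$ over products of chords, as the Thomas–Yau picture demands. We do not address whether semistable objects have special Lagrangian representatives.

Stability conditions which are rotated by an autoequivalence are said to be *of Gepner type* [Tod13]. Kikuta, Ouchi and Takahashi [KOT19] showed that, on a fractionally Calabi–Yau category, the Serre-invariant ones are those whose global dimension equals the Serre dimension. For Dynkin quivers they were found in [Tak05, KST07] by listing the indecomposable objects. This is impossible for $A_\ell^{(m)}$, which is wild in general.

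The case $m=1$ with coefficients belongs to a conjecture of Haiden, Katzarkov and Simpson [HKS21], and is closely related to matrix factorisations of Fermat polynomials. Gepner type stability conditions on matrix factorisations were recently constructed for quintic threefolds [OAI26] and for all smooth projective hypersurfaces [ALT26], see also [Wu26]. Our contribution concerns $m\ge2$, where, to our knowledge, Corollary B was available only in cases which reduce to these by a derived equivalence. The proof is independent of these works.

The article is organised as follows.

#### 1. Higher Auslander algebras via quantum exterior algebras

We realise $\operatorname{perf}A_\ell^{(m)}$ as the stable category of an exterior algebra in the Verlinde category of $\mathfrak{gl}_{m+1}$. This version of the Bernstein–Gelfand–Gelfand correspondence rests on almost Koszul duality, as studied in [BBK02, Coo07, EP12]. It provides an action of the Verlinde category and two functorial filtrations. The construction applies to every module category, and for $m=1$ it yields all simply laced Dynkin quivers.

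#### 2. Equivariant sequences of stability conditions

The rotation moves the standard heart by as many as $m$ shifts, which is too far for a direct comparison. The Verlinde action divides it into $m+1$ steps. The key observation is that, if no step lowers phases, then no step raises them by more than $1$. We use the order on stability conditions from Li's work [Li25, Li26] and a graded form of the fusion-equivariance of [DHL23].

#### 3. Rotation invariance via averaging

We repeatedly replace a sequence of stability conditions by the sums of its consecutive terms, as in the classical iteration of midpoint polygons. The central charges converge to $Z_G$. The main point is that the support property holds uniformly along the iteration. We obtain Theorem A for all module categories at once, together with a sharp lower bound for masses (Theorem 3.1).

#### A. Sums of stability conditions

The appendix deduces from the deformation theorem that two sufficiently close stability conditions can be added.

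### Conventions

Stable $\infty$-categories are small, $\mathbb C$-linear and idempotent complete, and their tensor products are taken over $\mathbb C$.

Stability conditions $\sigma=(Z,\mathcal P)$ are those of [Bri07]. The *mass* $\mu_\sigma(E)$ is the sum of $|Z|$ over the Harder–Narasimhan (HN) factors of $E$. We require the *support property*: $Z$ factors through a fixed homomorphism $v\colon K_0\to\Gamma$ to a lattice of finite rank, and $\|v(E)\|\le C\mu_\sigma(E)$ for a constant $C$. Autoequivalences are assumed to act on $\Gamma$.

For $a\in\mathbb R$, we write $\sigma+a$ for the stability condition with central charge $e^{i\pi a}Z$ in which all phases are raised by $a$. We write $\sigma\le\sigma'$ if $\operatorname{Hom}(\mathcal P(\phi),\mathcal P'(\phi'))=0$ whenever $\phi>\phi'$. Equivalently, the extremal HN phases satisfy $\phi^\pm_\sigma\le\phi^\pm_{\sigma'}$. Thus
$$\sigma+a\le\sigma'\le\sigma+b\iff\mathcal P(\phi)\subset\mathcal P'([\phi+a,\phi+b])\text{ for all }\phi.$$
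An autoequivalence $\Theta$ *rotates $\sigma$ by $s$* if $\Theta\mathcal P(\phi)=\mathcal P(\phi+s)$ and $Z\Theta=e^{i\pi s}Z$.

## 1. Higher Auslander algebras via quantum exterior algebras

### 1.1 The Verlinde category

Let $q=e^{i\pi/h}$, and let $\mathcal V$ be the semisimplification of the category of tilting modules over $U_q(\mathfrak{gl}_{m+1})$. It is a semisimple rigid braided category, graded by $\mathbb Z$, with the vector representation $V$ in degree $1$. We write $\Lambda^k$ and $\mathrm{Sym}^k$ for the quantum exterior and symmetric powers of $V$, and $\det=\Lambda^{m+1}$. We identify a paracyclic simplex $x$ with $(x_0,\dots,x_m)\in\mathbb Z^{m+1}$. The following facts are standard [AP95, BK01, GW90].

**(V1)** The simple objects $V_x$ are indexed by the non-degenerate paracyclic simplices. The object $V_x$ has highest weight $(x_m-m,\dots,x_1-1,x_0)$, degree $|x|=\sum_{a=0}^m(x_a-a)$ and dimension
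$$d(V_x)=\prod_{0\le a<b\le m}\frac{\sin(\pi(x_b-x_a)/h)}{\sin(\pi(b-a)/h)}>0.$$
Moreover, $\sum_kd(\Lambda^k)t^k=\prod_{a=0}^m(1+q^{m-2a}t)$, and $\mathrm{Sym}^k=0$ for $\ell\le k<h$.

**(V2)** The object $V_x\otimes\Lambda^k$ is the sum of the $V_y$ with $|y|=|x|+k$ and $y-x\in\{0,1\}^{m+1}$. For $k<\ell$, the object $V_x\otimes\mathrm{Sym}^k$ is the sum of the $V_y$ with $|y|=|x|+k$ and $x_a\le y_a<x_{a+1}$ for all $a$.

**(V3)** The braiding $c$ acts on $\mathrm{Sym}^2$ by $q$ and on $\Lambda^2$ by $-q^{-1}$. The double braiding acts on the summand $V_{x+e_a}$ of $V_x\otimes V$ by $q^{2(x_a-m)}$.

In particular, $\det$ and $J=\mathrm{Sym}^{\ell-1}\otimes\det$ are invertible, of degrees $m+1$ and $h$. They act on simplices by $x\mapsto x+1$ and $x\mapsto(x_{a+1})_a$, so that $J^{m+1}\cong\det^h$.

Let $R=\bigoplus_k\Lambda^k$ be the image in $\mathcal V$ of the quantum exterior algebra. Its pairings $\Lambda^k\otimes\Lambda^{m+1-k}\to\det$ are perfect. For $s\in\mathbb C^\times$, let $c^{(s)}$ be the braiding which equals $s^{kk'}c$ on objects of degrees $k$ and $k'$.

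**Lemma 1.1.**

1. *The algebra $R$ is commutative for $c^{(-q)}$. For $c^{(-1/q)}$ it is a bialgebra in which $V$ is primitive.*
2. *The Koszul complex $\mathrm{Sym}^{\ell-1}\otimes R\to\dots\to V\otimes R\to R$ has homology $\mathbf 1$ at its right end, $\mathrm{Sym}^{\ell-1}\otimes\det$ at its left end, and none elsewhere. The same holds with the tensor factors reversed.*

*Proof.* (1) It suffices to check this before semisimplification, where $R=T(V)/(\mathrm{Sym}^2)$. The braiding $c^{(-q)}$ is the identity on $\Lambda^2$, which gives commutativity. The braiding $c^{(-1/q)}$ is $-1$ on $\mathrm{Sym}^2$, so the relations are primitive.

(2) The quantum exterior algebra is Koszul, so before semisimplification its full Koszul complex is exact in each positive degree $e$. For $e<h$, the part of degree $e$ is obtained from a complex of modules over the semisimple Hecke algebra $H_e(q)$ by applying $\operatorname{Hom}_{H_e(q)}(-,V^{\otimes e})$. It is therefore contractible, and it remains so in $\mathcal V$, where the terms containing $\mathrm{Sym}^k$ with $k\ge\ell$ vanish. In degrees $\ge h$, the displayed complex has the single term $\mathrm{Sym}^{\ell-1}\otimes\det$. ∎

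### 1.2 The stable category of a module category

**Definition 1.2.** A *graded module category* is a non-zero semisimple $\mathbb Z$-graded right $\mathcal V$-module category $\mathcal M$ with finitely many simple objects in each degree. It is equipped with an additive function $d$ which is positive on non-zero objects and satisfies $d(L\otimes W)=d(L)d(W)$.

The main example is $\mathcal M=\mathcal V$. Other examples are the $\mathbb Z$-graded objects in any finite semisimple module category over quantum $\mathfrak{sl}_{m+1}$ at level $\ell-1$, with the Frobenius–Perron dimension.

Fix $\mathcal M$, and let $\mathcal M_R$ be the category of right $R$-modules in $\mathcal M$. Its simple objects are the simple objects $L$ of $\mathcal M$, and we write $|L|$ for the degree. The projective cover $L\otimes R$ is injective with socle $L\otimes\det$. Thus $\mathcal M_R$ is a Frobenius category. We denote its stable $\infty$-category by $\mathcal T$, the Serre functor of $\mathcal T$ by $\mathbb S$, and we put $M_L=L[|L|]$.

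The *$j$-th window* is the set of simple objects $L$ with $j\le|L|\le j+m$.

**Proposition 1.3.** *Let $L$ and $L'$ be simple.*

1. *We have $L\otimes J\cong L[-\ell]$ in $\mathcal T$. For $0\le k<\ell$ and $r\in\mathbb Z$,*
$$\operatorname{Hom}_{\mathcal T}(L,L'[k+\ell r])\cong\operatorname{Hom}_{\mathcal M}(L\otimes J^r\otimes\mathrm{Sym}^k,L').$$
*This space vanishes unless $|L'|-|L|=k+hr$.*
2. *Every window is a full exceptional collection. For distinct $L,L'$ in a window, $\operatorname{Hom}(L,L'[i])=0$ unless $i=|L'|-|L|>0$.*
3. *We have $\mathbb SL\cong(L\otimes\det^{-1})[-1]$.*
4. *The sum of the $M_L$ over a window is a tilting object. Its endomorphism algebra $B_{\mathcal M}$ is $m$-representation-finite of global dimension at most $m$.*

*Proof.* By Lemma 1.1(2), the complex $L\otimes\mathrm{Sym}^\bullet\otimes R$ begins a minimal projective resolution of $L$ with $\ell$-th syzygy $L\otimes J$. This proves (1).

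Within a window, $|k+hr|\le m$ forces $r=0$, which gives the vanishing in (2). The composition factors of $L\otimes R$ are $L$, $L\otimes\det$ and objects of intermediate degree. Hence each window generates the two adjacent ones, and so generates $\mathcal T$.

The Serre functor is the Nakayama functor followed by $[-1]$, which gives (3).

The object in (4) is tilting by (2). The algebra $B_{\mathcal M}$ is directed with $m+1$ levels, so its global dimension is at most $m$. By (1) and (3),
$$M_L[m]\cong M_{L\otimes J},\qquad \mathbb SM_L[-m]\cong M_{L\otimes\det^{-1}}.\tag{1.1}$$
Thus the $\mathbb S[-m]$-orbit of the tilting object has the $M_L$ as its indecomposable summands, and is stable under $\mathbb S$. This characterises $m$-representation-finite algebras [IO13, Theorem 3.1]. ∎

For $m=1$ the algebras $B_{\mathcal M}$ include the bipartite quivers of all types $\mathbb{ADE}$, by the classification in [Ost03].

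### 1.3 Two functorial filtrations

For $W\in\mathcal V$ and $E\in\mathcal M_R$, let $F_WE$ be $E\otimes W$, on which $R$ acts after braiding past $W$. Replacing $c$ by $c^{(s)}$ gives an isomorphic functor, as one sees by rescaling the homogeneous components of $E$. The functor $F_W$ is exact, preserves projective objects and has left adjoint $F_{W^*}$. Moreover, $F_{W'}F_W\cong F_{W\otimes W'}$.

Let $\mathcal C$ be a non-zero stable $\infty$-category and put $\mathcal D=\mathcal C\otimes\mathcal T$. The functors $F_W$ act on $\mathcal T$ and hence on $\mathcal D$. For simple $L$, the functor $X\mapsto X\boxtimes L$ from $\mathcal C$ to $\mathcal D$ is fully faithful. We denote its left adjoint $\mathrm{id}\otimes\operatorname{RHom}(-,L)^*$ by $E\mapsto E^L$, and put
$$\Phi(E)=\bigoplus_{0\le|L|<h}E^L\boxtimes L.$$
Every simple object is a shift of one occurring in this sum.

**Proposition 1.4.** *Let $E\in\mathcal D$.*

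1. *The object $E[-1]$ is an iterated extension of the $F_{\Lambda^k}E$ with $1\le k\le m+1$.*
2. *The object $\Phi(E)$ has a filtration with successive factors $F_{\mathrm{Sym}^k}E[k]$ for $k=0,\dots,\ell-1$.*

*Proof.* We construct filtrations of exact linear endofunctors of $\mathcal T$. They can then be tensored with $\mathcal C$.

(1) For $E\in\mathcal M_R$, the bialgebra structure defines a diagonal action of $R$ on $E\otimes R$. The map to this module from the free module on $E\otimes\mathbf 1$ is unitriangular, so $E\otimes R$ is projective. The submodules $E\otimes R_{\ge k}$ form a functorial filtration with factors $F_{\Lambda^k}E$, and the top factor is $E$.

(2) Let $K(E)$ be the Koszul complex
$$E\otimes\mathrm{Sym}^{\ell-1}\to\dots\to E\otimes V\to E.$$
Since $R$ is commutative for $c^{(-q)}$, this is a complex of $R$-modules with terms $F_{\mathrm{Sym}^k}E$. So $K$ is an endofunctor of $\mathcal T$ with the required filtration, and we must show that $K\simeq\Phi$.

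The differential of $K(L)$ is zero, so there is a projection $p_L\colon K(L)\to L$. By the Yoneda lemma, these projections define a natural transformation
$$\eta_E\colon K(E)\longrightarrow\Phi(E)=\bigoplus_{L,i}\operatorname{Hom}(E,L[i])^*\otimes L[i],$$
whose component at $g\colon E\to L[i]$ is $p_L[i]\circ K(g)$.

We claim that this component is a split epimorphism when $g\ne0$. We may assume that $i=0$, that $E$ is a module without projective summands, and that $g$ is a map of modules. Lift the projective cover $P\to L$ to $E$. The lift is not injective, so it factors through $P/\operatorname{soc}P$. By Lemma 1.1(2), the quotient $Q$ of $K(P)$ by $\operatorname{soc}P\otimes\mathrm{Sym}^{\ell-1}$ is a resolution of $L$. The composite
$$Q\to K(P/\operatorname{soc}P)\to K(E)\to K(L)\to L$$
is its augmentation, which proves the claim.

The objects $L[i]$ with $0\le|L|<h$ have endomorphism ring $\mathbb C$ and are pairwise non-isomorphic by Proposition 1.3(1). The claim therefore implies that $\eta_E$ is a split epimorphism. If $E$ is simple, then both $K(E)$ and $\Phi(E)$ are isomorphic to $\bigoplus_{k<\ell}(E\otimes\mathrm{Sym}^k)[k]$, again by Proposition 1.3(1). Hence $\eta$ is invertible on simple objects, and these generate $\mathcal T$. ∎

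### 1.4 Relation to the higher Waldhausen $\mathsf S_\bullet$-constructions

**Proposition 1.5.** *Let $\mathcal M=\mathcal V$ and write $M_x=M_{V_x}$. Then $\bigoplus_{x_0=0}M_x$ is a tilting object of $\mathcal T$ with endomorphism algebra $A_\ell^{(m)}$.*

*Proof.* By Proposition 1.3(1) and (V2), the space $\operatorname{Hom}(M_x,M_y[i])$ vanishes unless $m$ divides $i$, and
$$\operatorname{Hom}(M_x,M_y)=\begin{cases}\mathbb C&\text{if }x_a\le y_a<x_{a+1}\text{ for all }a,\\0&\text{otherwise.}\end{cases}\tag{1.2}$$
The condition in (1.2) says that $x\le y$ and that every simplex in the box $[x,y]$ is non-degenerate.

*The object is tilting.* Let $x_0=y_0=0$. By (1.1), a non-zero map $M_x\to M_y[mr]$ requires $y_r\ge0$ and $y_{m+r}<h$, hence $r=0$. Up to shift, every simple object is some $V_x$ with $0\le x_0<\dots<x_m\le n$. If $x_0>0$, the composition series of $V_{x-1}\otimes R$ expresses $V_x$ through objects of the same kind and smaller degree. So the objects with $x_0=0$ generate $\mathcal T$.

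*Paths.* As for any quadratic algebra, the Yoneda product of $k$ classes in $\operatorname{Ext}^1$ is computed, for $k<\ell$, by restricting the composite map $V_x\otimes V^{\otimes k}\to V_y$ to $V_x\otimes\mathrm{Sym}^k$. Hence the spaces (1.2) are spanned by paths of arrows $M_x\to M_{x+e_a}$.

Suppose that $a\ne b$ and that $x+e_a$ and $x+e_b$ are non-degenerate. We claim that the path $x\to x+e_a\to x+e_a+e_b$ is non-zero. Otherwise the corresponding map $f\colon V_x\otimes V\otimes V\to V_{x+e_a+e_b}$ satisfies $fc=-q^{-1}f$. Let $D_1$ be the double braiding of $V_x$ with $V$, and $D_2$ that of $V_x\otimes V$ with $V$. Then $D_2=cD_1c$, so (V3) gives $q^{2x_b}=q^{2x_a-2}$. Thus $x_a\equiv x_b+1$ modulo $h$, which makes $x+e_b$ degenerate. This proves the claim.

*Normalisation.* The two paths around a non-degenerate unit square thus differ by a non-zero scalar. We rescale the arrows ending at $y$, by induction on $|y|$, to make all these scalars $1$. The directions $a\ge1$ for which $y-e_a$ is non-degenerate span a non-degenerate cube below $y$. Fix one such direction $a_0$, and rescale the other arrows so that the squares in directions $a_0,a$ commute. For two further directions $a,b$, five faces of the $3$-cube in directions $a_0,a,b$ now commute. Its diagonal is non-zero by (1.2), so the sixth face commutes too.

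The endomorphism algebra is therefore the linearisation of the poset $\Delta(m-1,n-1)$ modulo degenerate simplices. This is $A_\ell^{(m)}$ by [DJW19, §1.2]. ∎

By (1.1), the $M_x$ are the objects so named in the introduction. Restriction to the projective slice [DJW19, §2.1] gives
$$\mathsf S_n^{\langle m\rangle}(\mathcal C)\simeq\mathcal C\otimes\operatorname{perf}A_\ell^{(m)}\simeq\mathcal D,$$
naturally in $\mathcal C$. The paracyclic rotation corresponds to
$$\rho=\mathrm{id}\otimes\mathbb S^{-1}[m],$$
see [DJW19, §§2.2–2.3] and [DJL21]. For general $\mathcal M$ we take this formula as the definition of $\rho$.

## 2. Equivariant sequences of stability conditions

From now on, $\mathcal M$ is arbitrary and $(Z,\mathcal P)$ is a stability condition on $\mathcal C$ with lattice $\Gamma$. On $\mathcal D$ we use the lattice $\Gamma\otimes K_0(\mathcal T)$.

### 2.1 Equivariance

Let $\mathcal Z$ be the space of functions $z\colon\mathbb Z\to\mathbb C$ which satisfy $\sum_kd(\Lambda^k)z(j-k)=0$ for all $j$. The values $z(-m),\dots,z(0)$ can be prescribed freely, and they determine $z$. Since $K_0(\mathcal T)$ is the quotient of $K_0(\mathcal M)$ by the classes of the modules $L\otimes R$, each $z\in\mathcal Z$ defines central charges
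$$Z_j^z(X\boxtimes L)=d(L)\,z(j-|L|)\,Z(X),\qquad j\in\mathbb Z.$$
If $W$ has degree $k$, then $Z^z_{j+k}F_W=d(W)Z_j^z$.

**Definition 2.1.** A sequence of stability conditions $\sigma_j=(Z_j^z,\mathcal P_j)$ on $\mathcal D$ is *equivariant* if $F_W\mathcal P_j(\phi)\subset\mathcal P_{j+k}(\phi)$ for all $j,k,\phi$ and all $W$ of degree $k$. It is *increasing* if $\sigma_j\le\sigma_{j+1}$ for all $j$.

The next argument is a graded version of one in [DHL23].

**Lemma 2.2.** *Let $(z_t)_{t\in[0,1]}$ be a path in $\mathcal Z$, and let $\sigma_{j,t}$ be paths of stability conditions with central charges $Z_j^{z_t}$. If $(\sigma_{j,0})_j$ is equivariant, then so is $(\sigma_{j,t})_j$ for every $t$.*

*Proof.* By uniqueness of path lifts, the autoequivalence $F_{\det}$ carries $\sigma_{j,t}$ to $\sigma_{j+m+1,t}$ for all $t$. So only finitely many $j$ and finitely many simple $W$ matter. Equivariance is a closed condition on $t$, since the extremal HN phases are continuous.

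To see that it is open, let $t$ be close to a parameter at which it holds, and omit $t$ from the notation. Then, for all $W$ of degree $k$,
$$F_W\mathcal P_j(\phi)\subset\mathcal P_{j+k}([\phi-\tfrac14,\phi+\tfrac14]).$$
Let $0\ne E\in\mathcal P_j(\phi)$. Let $\psi$ be the largest $\sigma_{j+|W|}$-phase of an HN factor of $F_WE$, as $W$ runs through the simple objects. Choose $W$ attaining $\psi$, and let $A\to F_WE\to B$ be the triangle in which $A$ is the top HN factor.

The object $F_{W^*}F_WE$ lies in $\mathcal P_j(\le\psi)$ by maximality, and so does $F_{W^*}B[-1]$. Hence $F_{W^*}A\in\mathcal P_j([\psi-\frac14,\psi])$. Its central charge has phase $\psi$, so it is semistable of phase $\psi$. By adjunction it has a non-zero map to $E$, so $\psi\le\phi$.

Thus each $F_WE$ lies in $\mathcal P_{j+k}([\phi-\frac14,\phi])$. Its central charge has phase $\phi$, so it is semistable of phase $\phi$. ∎

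### 2.2 Increasing sequences

**Lemma 2.3.** *An increasing equivariant sequence satisfies $\sigma_{j+1}\le\sigma_j+1$.*

*Proof.* Let $E\in\mathcal P_j(\phi)$. For $k\ge1$ we have $E\in\mathcal P_{j+1-k}(\le\phi)$, and therefore $F_{\Lambda^k}E\in\mathcal P_{j+1}(\le\phi)$. Proposition 1.4(1) gives $E[-1]\in\mathcal P_{j+1}(\le\phi)$. ∎

**Lemma 2.4.** *Let $(\sigma_j)$ be increasing and equivariant. Fix $j$, a simple object $L$ and a closed interval $I$ of length less than $1$. Suppose that $\mathcal P(\phi)\boxtimes L\subset\mathcal P_j(\phi+I)$ for all $\phi$. Then*
$$\mathcal P(\phi)\boxtimes L\subset\mathcal P_j(\phi+\psi)\quad\text{for all }\phi,$$
*where $\psi$ is the unique element of $I$ with $z(j-|L|)\in\mathbb R_{>0}e^{i\pi\psi}$.*

*Proof.* We first show, in the spirit of [Pol07], that $\mathcal C\boxtimes L$ is closed under HN factors. Let $A$ be the top $\sigma_j$-factor of an object $X\boxtimes L$, and let $\chi$ be its phase. By Lemma 2.3, $A\in\mathcal P_{j-k}(\ge\chi-k)$ for $k\ge0$. Hence $F_{\mathrm{Sym}^k}A[k]\in\mathcal P_j(\ge\chi)$. By Proposition 1.4(2), the summand $A^L\boxtimes L$ of $\Phi(A)$ lies in $\mathcal P_j(\ge\chi)$.

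The map $A\to X\boxtimes L$ factors through $A^L\boxtimes L$ by adjunction. In turn, $A^L\boxtimes L\to X\boxtimes L$ factors through the truncation $A$. By the universal property of the truncation, $A$ is a retract of $A^L\boxtimes L$. So $A$ lies in $\mathcal C\boxtimes L$, and by induction so do the other HN factors.

Thus $\mathcal P_j$ restricts to a slicing $\mathcal P'$ of $\mathcal C$, compatible with the central charge $d(L)z(j-|L|)Z$, such that $\mathcal P(\phi)\subset\mathcal P'(\phi+I)$. This inclusion shows that $\psi$ exists. Then (B1) in the appendix gives $\mathcal P'(\phi+\psi)=\mathcal P(\phi)$. ∎

### 2.3 An initial sequence

Fix $\alpha=1/(8h)$.

**Definition 2.5.** An equivariant sequence is *admissible* if

1. $\sigma_j+\alpha\le\sigma_{j+1}$ for all $j$, and
2. there is a function $\psi\colon\mathbb Z\to\mathbb R$ with $\mathcal P(\phi)\boxtimes L\subset\mathcal P_j(\phi+\psi(j-|L|))$ for all $j$, $\phi$ and simple $L$.

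**Proposition 2.6.** *There is an admissible sequence with $z(j)=e^{i\pi\alpha j}$ for $-m\le j\le0$.*

*Proof.* *Step 1: the sequence defined by the windows.* Let $\mathcal P_j^\circ(\phi)$ be the extension closure of the objects $X\boxtimes L$ with $X\in\mathcal P(\phi)$ and $L$ in the $j$-th window.

Let $X$ and $Y$ be semistable, with $X$ of larger phase, and let $L,L'$ lie in this window. By Proposition 1.3(2), we have $\operatorname{Hom}(X\boxtimes L,Y\boxtimes L')=0$. If $L\ne L'$, we also have $\operatorname{Hom}(X\boxtimes L,Y\boxtimes L'[1])=0$.

Every object of $\mathcal D$ has a filtration with one factor $X_L\boxtimes L$ for each $L$ in the window. Refine it by the HN filtrations of the $X_L$. The second vanishing lets us exchange adjacent factors until their phases are in decreasing order. So $\mathcal P_j^\circ$ is a slicing.

Let $z^\circ\in\mathcal Z$ be equal to $1$ on $[-m,0]$. Then $\sigma_j^\circ=(Z_j^{z^\circ},\mathcal P_j^\circ)$ inherits the support property from $\mathcal C$, and the sequence is clearly equivariant. If $|L|=j$, then $L[-1]=\operatorname{rad}(L\otimes R)$ has its composition factors in the next window. Therefore
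$$\sigma_j^\circ\le\sigma_{j+1}^\circ\le\sigma_j^\circ+1.\tag{2.1}$$

*Step 2: deformation.* Let $z$ be as in the statement. On $\sigma_j^\circ$-semistable objects, the ratio $Z_j^z/Z_j^{z^\circ}$ is a convex combination of the numbers $e^{-i\pi\alpha k}$ with $0\le k\le m$. Lemmas A.1 and 2.2 give an equivariant sequence $\sigma_j=(Z_j^z,\mathcal P_j)$ with
$$\sigma_j^\circ-\alpha m\le\sigma_j\le\sigma_j^\circ.\tag{2.2}$$

*Step 3: the overlap of two hearts.* Put $\mathcal A_j=\mathcal P_j^\circ((-\frac12,\frac12])$ and $\mathcal K=\mathcal A_j\cap\mathcal A_{j+1}$. Define $U\colon K_0(\mathcal D)\to\mathbb C$ by
$$U(X\boxtimes L)=\begin{cases}Z(X)&\text{if }|L|=j,\\0&\text{if }j<|L|\le j+m.\end{cases}$$
Then $U(X\boxtimes L)=-Z(X)$ for $|L|=j+m+1$. So the non-zero values of $U$ on $\mathcal A_j$ and on $\mathcal A_{j+1}$ lie in opposite half-open half-planes.

It follows that $\mathcal K$ consists of the objects of either heart on which $U$ vanishes. These are the objects built from the $X\boxtimes L$ with $j<|L|\le j+m$. In particular, $\mathcal K$ is a Serre subcategory of both hearts, and
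$$Z_{j+1}^z=e^{i\pi\alpha}Z_j^z\quad\text{on }\mathcal K.\tag{2.3}$$

*Step 4: condition (1).* Let $f\colon E\to G$ with $E\in\mathcal P_j(\phi)$, $G\in\mathcal P_{j+1}(\phi')$ and $\phi'<\phi+\alpha$. We must show that $f=0$. After rotating the stability condition on $\mathcal C$, we may assume that $\phi=0$. If $\phi'<-\alpha m$, then $f=0$ by (2.1) and (2.2). Otherwise $E\in\mathcal A_j$ and $G\in\mathcal A_{j+1}$.

By (2.1), the two hearts are related by a tilt, and $(\mathcal A_j\cap\mathcal A_{j+1}[1],\mathcal K)$ is a torsion pair in $\mathcal A_j$. Hence $f$ factors through a quotient $H\in\mathcal K$ of $E$. Let $N$ be the image of $H\to G$ in $\mathcal A_{j+1}$. By Step 3, $N$ lies in $\mathcal K$ and is a quotient of $E$ in $\mathcal A_j$.

Thus $N$ is an extension of $E$ and an object of $\mathcal A_j[1]$. It is also an extension of $G$ and an object of $\mathcal A_{j+1}[-1]$. Using (2.2), we obtain
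$$N\in\mathcal P_j([0,\tfrac12])\cap\mathcal P_{j+1}((-\tfrac12-\alpha m,\phi']).$$
Since $\phi'<\alpha$, this contradicts (2.3) unless $N=0$.

*Step 5: condition (2).* For $L$ in the $j$-th window, apply Lemma 2.4 with $I=[-\alpha m,0]$. By Step 4 and Lemma 2.3, we have $\sigma_j+\alpha\le\sigma_{j+1}\le\sigma_j+1$. So once $\psi(i)$ is defined, Lemma 2.4 with $I=\psi(i)\pm[\alpha,1]$ defines $\psi(i\pm1)$. ∎

## 3. Rotation invariance via averaging

### 3.1 The main theorem

**Theorem 3.1.** *Let $\mathcal M$ be a graded module category and $(Z,\mathcal P)$ a stability condition on $\mathcal C$. There is a stability condition $\sigma_G=(Z_G,\mathcal P_G)$ on $\mathcal D\simeq\mathcal C\otimes\operatorname{perf}B_{\mathcal M}$ with the following properties.*

1. *We have $Z_G(X\boxtimes M_L)=d(L)\,e^{i\pi m|L|/h}Z(X)$.*
2. *The functor $\rho$ rotates $\sigma_G$ by $m(m+1)/h$. If a linear autoequivalence $\Theta$ rotates $(Z,\mathcal P)$ by $s$, then $\Theta\otimes\mathrm{id}$ rotates $\sigma_G$ by $s$.*
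3. *If $X$ is stable (resp. semistable) of phase $\phi$, then $X\boxtimes M_L$ is stable (resp. semistable) of phase $\phi+m|L|/h$.*
4. *For every $E\in\mathcal D$,*
$$\sum_{0\le|L|<h}d(L)\,\mu_{\mathcal C}(E^L)\le\Big(\sum_{k<\ell}d(\mathrm{Sym}^k)\Big)\mu_{\sigma_G}(E).$$

For $\mathcal C=\operatorname{perf}\mathbb C$ with $Z(\mathbb C)=1$, the number $\mu_{\mathcal C}(E^L)$ is the total dimension of $\operatorname{Hom}^*(E,M_L)$. So (4) bounds the size of a semistable complex by its central charge. Equality holds for the objects $M_L$.

We deduce the theorem from the uniform estimate in Proposition 3.4.

### 3.2 Averaging

Put $\theta=\ell/h\in(0,1)$, $u=e^{i\pi\alpha}$ and $\kappa=u+e^{i\pi\theta}$.

**Lemma 3.2.** *There is a constant $\gamma>0$ with the following property. For every admissible sequence $(\sigma_j)$ with function $z$, there is an admissible sequence $(\sigma'_j)$ with function*
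$$z'(j)=\kappa^{-1}\big(uz(j)+z(j+1)\big)$$
*such that $\mu_{\sigma_j'}\ge\gamma(\mu_{\sigma_j}+\mu_{\sigma_{j+1}})$.*

*Proof.* By Lemma 2.3, we have $\sigma_j+\alpha\le\sigma_{j+1}\le(\sigma_j+\alpha)+(1-\alpha)$. So Proposition A.2 applies with $w=1-\alpha$. It provides the sum $\sigma_j'=(\sigma_j+\alpha)\boxplus\sigma_{j+1}$ and the bound on masses.

The new sequence is equivariant by Lemma 2.2. It satisfies
$$\sigma_j'+\alpha\le\sigma_{j+1}+\alpha\le\sigma_{j+1}'.$$
The second condition of admissibility follows from Lemma 2.4 with $I=[\psi(i)+\alpha,\psi(i+1)]$, where $i=j-|L|$. Finally, we rescale and rotate all terms alike in order to divide the central charges by $\kappa$. ∎

Let $(\sigma_j^r)_j$ be the result of applying Lemma 3.2 $r$ times to the sequence of Proposition 2.6. Denote its function by $z_r$ and its masses by $\mu_j^r$.

**Lemma 3.3.** *The functions $z_r$ converge uniformly to $z_\infty(j)=c_0e^{i\pi\theta j}$ for some $c_0\ne0$.*

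*Proof.* By (V1), the space $\mathcal Z$ has the basis $j\mapsto\omega_a^j$, where $\omega_a=e^{i\pi(\ell+2a)/h}$ and $0\le a\le m$. Write $z_0(j)=\sum_ac_a\omega_a^j$. Since $z_0(j)=u^j$ for $-m\le j\le0$, Lagrange interpolation gives
$$c_0=(\omega_0/u)^m\prod_{a=1}^m\frac{u-\omega_a}{\omega_0-\omega_a}\ne0.$$
Each averaging step multiplies $c_a$ by $(u+\omega_a)/(u+\omega_0)$. The phases of the $\omega_a$ lie in $[\theta,2-\theta]$, and $0<\alpha<\theta$. So $\omega_0$ is strictly closer to $u$ than the other $\omega_a$, and the multiplier has modulus less than $1$ for $a\ge1$. ∎

### 3.3 The uniform support property

Convergence of the central charges is not enough, since semistable objects could become massless in the limit. The second filtration of Proposition 1.4 rules this out.

**Proposition 3.4.** *There is a constant $C$ such that $\|v(E)\|\le C\mu_j^r(E)$ for all $E\in\mathcal D$, all $j$ and all sufficiently large $r$.*

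*Proof.* By admissibility, the functors $-\boxtimes L$ and $F_W$ send HN filtrations to HN filtrations. Hence, for $W$ of degree $k$,
$$\mu_j^r(X\boxtimes L)=d(L)\,|z_r(j-|L|)|\,\mu_{\mathcal C}(X),\qquad\mu_j^r(F_WE)=d(W)\,\mu_{j-k}^r(E).$$
Mass is additive on direct sums, and subadditive on triangles by (B3). So Proposition 1.4(2) gives
$$\sum_{0\le|L|<h}d(L)\,|z_r(j-|L|)|\,\mu_{\mathcal C}(E^L)\le\sum_{k<\ell}d(\mathrm{Sym}^k)\,\mu_{j-k}^r(E).\tag{3.1}$$

For large $r$ we have $|z_r|\ge|c_0|/2$ everywhere. The linear map $v(E)\mapsto(v(E^L))_L$ is injective, because the Euler form is unitriangular on a window. By the support property on $\mathcal C$, there is therefore a constant $C'$, independent of $r$ and $j$, with
$$\|v(E)\|\le C'\sum_{k<\ell}\mu_{j-k}^r(E).$$
On the other hand, applying Lemma 3.2 $\ell-1$ times gives
$$\mu_{j-\ell+1}^{r+\ell-1}(E)\ge\gamma^{\ell-1}\sum_{k<\ell}\mu_{j-k}^r(E).$$
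The claim follows with $C=C'\gamma^{1-\ell}$. ∎

*Proof of Theorem 3.1.* Choose $\varepsilon>0$ with $2\varepsilon<\min(\theta,1-\theta)$. By Lemma 3.3 and Proposition 3.4, the ratio $Z_j^{z_\infty}/Z_j^{z_r}$ tends to $1$ uniformly on $\sigma_j^r$-semistable objects. The convergence is also uniform in $j$, by periodicity under $F_{\det}$. For one large $r$, Lemmas A.1 and 2.2 thus give an equivariant sequence $(\tau_j)$ with function $z_\infty$ and
$$\sigma_j^r-\varepsilon\le\tau_j\le\sigma_j^r+\varepsilon.$$

It follows that $\tau_j-2\varepsilon\le\tau_{j+1}\le\tau_j+1+2\varepsilon$. The stability conditions $\tau_{j+1}$ and $\tau_j+\theta$ have the same central charge. By the choice of $\varepsilon$, (B1) applies to them and gives
$$\tau_{j+1}=\tau_j+\theta.\tag{3.2}$$

In particular, $(\tau_j)$ is increasing. By Lemma 2.4, applied with intervals of length $2\varepsilon$, it is admissible. By (3.2), its function $\psi$ satisfies $\psi(i)=\psi(0)+\theta i$. We rescale and rotate so that $c_0=1$ and $\psi(0)=0$, and put $\sigma_G=\tau_0$.

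Since $1-\theta=m/h$, statement (1) and the semistable case of (3) follow. Statement (4) is inequality (3.1) for the sequence $(\tau_j)$.

*Statement (2).* Every step of the construction lifted a path of central charges. Thus there is a single path $(z_t)$ in $\mathcal Z$ such that, for each $j$, the lift of $Z_j^{z_t}$ starting at $\sigma_j^\circ$ ends at $\tau_j$.

By Proposition 1.3(3), the functor $\rho[-m-1]$ sends $X\boxtimes L$ to $X\boxtimes(L\otimes\det)$. So it carries $\sigma_j^\circ$ to $\sigma_{j+m+1}^\circ$ and $Z_j^{z_t}$ to $Z_{j+m+1}^{z_t}$. By uniqueness of lifts, it carries $\tau_0$ to $\tau_{m+1}$. By (3.2), this means that $\rho$ rotates $\sigma_G$ by $(m+1)(1-\theta)=m(m+1)/h$. Likewise, $\Theta\otimes\mathrm{id}$ rotates $\sigma_0^\circ$ by $s$, and hence rotates the whole lifted path by $s$.

*The stable case of (3).* Let $X$ be stable, let $\phi$ be the phase of $X\boxtimes L$, and let $A$ be a simple subobject of $X\boxtimes L$ in $\mathcal P_G(\phi)$. By (3.2), the object $F_{\mathrm{Sym}^k}A[k]$ is semistable of phase $\phi+km/h$. So Proposition 1.4(2) gives a map $A\to\Phi(A)$ with cone in $\mathcal P_G(>\phi)$. Hence $A$ surjects onto the HN factor $Q$ of phase $\phi$ of $\Phi(A)$.

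By the semistable case, $Q$ is a direct sum of objects $Y_{L'}\boxtimes L'$, where each $Y_{L'}$ is semistable or zero. The inclusion of $A$ factors through $A^L\boxtimes L$, and thus through $Y_L\boxtimes L$. So $Y_L\ne0$, and since $A$ is simple, $A\cong Y_L\boxtimes L$.

The inclusion therefore comes from a non-zero map $Y_L\to X$ between semistable objects of equal phase. This map is surjective because $X$ is stable. Hence $A=X\boxtimes L$. ∎

### 3.4 Serre-invariant stability conditions

*Proof of Theorem A.* Take $\mathcal M=\mathcal V$ and use §1.4. We have
$$\zeta^{x_b}-\zeta^{x_a}=2i\,q^{x_a+x_b}\sin(\pi(x_b-x_a)/h).$$
By (V1), the product in Theorem A(1) thus equals $d(V_x)e^{i\pi m|x|/h}$, and Theorem 3.1 applies. ∎

Corollary B is the case $\mathcal M=\mathcal V$ of the following statement.

**Corollary 3.5.** *The category $\operatorname{perf}B_{\mathcal M}$ has a stability condition for which all $M_L$ are stable and which $\mathbb S$ rotates by $s=m(n-m)/(n+1)$. Its global dimension is $s$, which is the minimum over all stability conditions. Every finite tensor product of algebras $B_{\mathcal M}$, with arbitrary values of $m$ and $n$, also has a Serre-invariant stability condition.*

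*Proof.* Take $\mathcal C=\operatorname{perf}\mathbb C$. The functor $\mathbb S=\rho^{-1}[m]$ rotates $\sigma_G$ by $m-m(m+1)/h=s$. By Serre duality, the global dimension of $\sigma_G$ is $s$.

A stability condition of global dimension $g$ satisfies $\phi^+(\mathbb SE)\le\phi^+(E)+g$ for all non-zero $E$ [KOT19, Lemma 4.1]. By (1.1) and $J^{m+1}\cong\det^h$, we have $\mathbb S^hM_L\cong M_L[hs]$. Hence $g\ge s$.

The last statement follows from Theorem 3.1(2) by induction on the number of factors, taking for $\Theta$ the Serre functor of $\mathcal C$. ∎

## A. Sums of stability conditions

### A.1 Deformation within a sector

The map $\sigma\mapsto Z$ is a local homeomorphism from a Hausdorff space [Bri07], so lifts of paths are unique. We use three further results.

**(B1)** [Bri07, Lemma 6.4] If $\sigma$ and $\sigma'$ have the same central charge and $\sigma-w\le\sigma'\le\sigma+w$ for some $w<1$, then $\sigma=\sigma'$. This does not require the support property.

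**(B2)** [BMS16, Proposition A.5], [Bay19] Let $Q$ be a real quadratic form on $\Gamma_{\mathbb R}$ which is non-negative on $\sigma$-semistable objects. Let $\Omega$ be the set of central charges on whose kernel $Q$ is negative definite, and suppose that $Z\in\Omega$. Then the component of $\sigma$ in the preimage of $\Omega$ is a covering of the component of $Z$ in $\Omega$. At each of its points, $Q$ is non-negative on semistable objects.

**(B3)** [Ike21] For every exact triangle $A\to E\to B$, we have $\mu_\sigma(E)\le\mu_\sigma(A)+\mu_\sigma(B)$.

**Lemma A.1.** *Let $\sigma=(Z,\mathcal P)$ be a stability condition, let $Z'\in\operatorname{Hom}(\Gamma,\mathbb C)$, and let $a\le0\le b<a+1$. Suppose that the ratios $Z'(E)/Z(E)$, for semistable $E$, lie in a compact subset of the sector $\mathbb R_{>0}e^{i\pi[a,b]}$. Then the segment $(1-t)Z+tZ'$ lifts to a path $\sigma_t$ starting at $\sigma$, and*
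$$\sigma+a\le\sigma_t\le\sigma+b.$$
*Moreover, for $b-\frac12<\beta<a+\frac12$, every $\sigma_t$-semistable object satisfies $\operatorname{Re}(e^{-i\pi\beta}Z'\overline Z)\ge0$.*

*Proof.* We first recall that $\mathcal P(\ge0)$ and $\mathcal P(\le0)$ are constant along any path on which $\operatorname{Im}Z$ is constant (cf. [Bay19, Li25]). Indeed, let $\mathcal P$ and $\mathcal P'$ be slicings on such a path at distance less than $\frac14$, and let $E\in\mathcal P(\ge0)$. Take the triangle $A\to E\to B$ with $A\in\mathcal P'(\ge0)$ and $B\in\mathcal P'(<0)$. As an extension of $E$ and $A[1]$, the object $B$ lies in $\mathcal P([0,\frac14])\cap\mathcal P'([-\frac14,0))$. Comparing imaginary parts gives $B=0$. The other inclusions are symmetric or dual.

Fix $\beta$ as in the statement, so that $|\beta|<\frac12$. By the support property, for small $\delta>0$ the form
$$Q=\operatorname{Re}(e^{-i\pi\beta}Z'\overline Z)-\delta\|\cdot\|^2$$
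is non-negative on $\sigma$-semistable objects. It is negative definite on the kernel of $(1-t)e^{i\pi s}Z+tZ'$ for all $t\in[0,1]$ and all $s$ between $0$ and $\beta$. By (B2), this family lifts. This gives the path $\sigma_t$ and the last assertion. It also shows that the segment from $\widetilde Z=e^{i\pi\beta}Z$ to $Z'$ lifts to a path from $\sigma+\beta$ to $\sigma_1$.

We claim that an object which is $(\sigma+\beta)$-semistable of phase $\phi$ has all its $\sigma_1$-phases in $[\phi-\frac12,\phi+\frac12]$. After a common rotation, we may assume that $\phi=0$. We have
$$Q=\operatorname{Re}\widetilde Z\operatorname{Re}Z'+\operatorname{Im}\widetilde Z\operatorname{Im}Z'-\delta\|\cdot\|^2.$$
So $Q$ is negative definite on the kernel of
$$\operatorname{Re}\big((1-s)\widetilde Z+sZ'\big)+i\operatorname{Im}\big((1-t)\widetilde Z+tZ'\big)$$
for all $(s,t)\in[0,1]^2$. This square lifts by (B2), and its diagonal ends at $\sigma_1$.

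We now reach $\sigma_1$ along two sides of the square. Varying $s$ preserves the subcategory $\mathcal P(0)$, by the first paragraph. Varying $t$ then preserves $\mathcal P([-\frac12,\frac12])$. This proves the claim.

Thus $\sigma+\beta-\frac12\le\sigma_1\le\sigma+\beta+\frac12$. Letting $\beta$ tend to the two ends of its range gives $\sigma+a\le\sigma_1\le\sigma+b$. For general $t$, apply this to $(1-t)Z+tZ'$ in place of $Z'$. ∎

### A.2 The sum

**Proposition A.2.** *Let $\sigma\le\sigma'\le\sigma+w$ with $0\le w<1$. The segment from $Z$ to $Z'$ lifts to a path from $\sigma$ to $\sigma'$. Let $\sigma\boxplus\sigma'$ be its midpoint, rescaled to have central charge $Z+Z'$. Then $\sigma\le\sigma\boxplus\sigma'\le\sigma'$, and*
$$\mu_{\sigma\boxplus\sigma'}\ge\cos\frac{\pi w}2\,\cos\frac{\pi(1+w)}4\,\big(\mu_\sigma+\mu_{\sigma'}\big).$$

*Proof.* If $E$ is $\sigma$-semistable, then $Z'(E)/Z(E)$ has phase in $[0,w]$, and $|Z'(E)|\ge\cos(\pi w/2)\mu_{\sigma'}(E)$. By the two support properties, the modulus of this ratio is bounded above and bounded away from zero. Lemma A.1 therefore gives a path with $\sigma\le\sigma_t\le\sigma+w$, and $\sigma_1=\sigma'$ by (B1).

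The same lemma applies to $\sigma'$ and the sector $[-w,0]$. By uniqueness of lifts it yields the reversed path, so $\sigma_t\le\sigma'$.

Now let $E$ be semistable for $\sigma\boxplus\sigma'$. By the last assertion of Lemma A.1 with $\beta=w/2$, the angle between $Z(E)$ and $Z'(E)$ is at most $\pi(1+w)/2$. Hence
$$|Z(E)+Z'(E)|\ge\cos\frac{\pi(1+w)}4\,\big(|Z(E)|+|Z'(E)|\big).$$
The $\sigma$-phases of $E$ lie in an interval of length $w$, so $|Z(E)|\ge\cos(\pi w/2)\mu_\sigma(E)$. The same holds for $\sigma'$. This proves the inequality for semistable $E$. The general case follows by applying (B3) to the HN filtration for $\sigma\boxplus\sigma'$. ∎
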